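# All relations among multiple Eisenstein series, finite multiple zeta values and v-adic multiple zeta values over $\mathbb F_q[\theta]$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a basis and a complete set of linear relations for the multiple Eisenstein series of every rank $r\ge2$ in positive characteristic. These series generate a polynomial algebra over the ring of Drinfeld modular forms. The proof rests on a structure theorem for truncated sums. From its rank one case we deduce the function field Kaneko–Zagier conjecture, the dimensions of the spaces of finite multiple zeta values, and the Chang–Chen–Mishiba conjecture on $v$-adic multiple zeta values at every finite place.

## 1. Introduction

Let $A=\mathbb F_q[\theta]$ have characteristic $p$, and put $K=\mathbb F_q(\theta)$ and $k=\mathbb C_\infty$. An *index* is a finite, possibly empty, sequence $\mathbf s=(s_1,\dots,s_m)$ of positive integers. Its weight is $\sum s_i$. Let $\mathcal I_Q$ consist of the empty index and the indices with all $s_i\le Q$ and $s_m<Q$.

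Let $z=(z_1,\dots,z_r)$ be a point of the Drinfeld space $\Omega^r$. An element $\lambda=\sum f_iz_i$ with $f_i\in A$ is *positive* if its first nonzero coefficient is monic. For positive elements, $\lambda\succ\lambda'$ means that this coefficient occurs earlier in $\lambda$ than in $\lambda'$, or in the same place with larger degree. Chang, Chen, Huang and Tsui [CCHT1] introduced the multiple Eisenstein series
$$E_r(\mathbf s;z)=\sum_{\lambda_1\succ\dots\succ\lambda_m\succ0}\lambda_1^{-s_1}\cdots\lambda_m^{-s_m}.$$
For $r=1$ these are Thakur's multiple zeta values $\zeta_A(\mathbf s)$. They proved that the $q$-shuffle product lifts to every rank, and asked whether linear relations lift.

### Multiple Eisenstein series

In rank one the following is known.

**Rank one theorem** ([CCM2], [IKLNP], with [ND], [Ch]). *The $\zeta_A(\mathbf s)$ with $\mathbf s\in\mathcal I_q$ form a basis of the $K$-span $\mathcal Z_\infty$ of all multiple zeta values. They are linearly independent over $\overline K$.*

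Lai [La] proved that $\mathcal Z_\infty$ is a polynomial algebra. For $r\ge2$, linear independence was known when the rank is large compared with the weight [CCHT2]. It was also known that relations are homogeneous and defined over $K$ [CCHT3]. We determine all of them. Let $\mathcal Z^{(r)}$ be the $k$-span of the $E_r(\mathbf s)$.

**Theorem A.** *Let $r\ge2$ and $Q=q^r$.*

1. *The $E_r(\mathbf s)$ with $\mathbf s\in\mathcal I_Q$ form a $k$-basis of $\mathcal Z^{(r)}$, and*
$$\sum_w\dim\mathcal Z^{(r)}_w\,x^w=\frac{1-x^Q}{1-x-x^2-\dots-x^Q}.$$
2. *The linear relations among the $E_r(\mathbf s)$ are spanned by the explicit relations $\Theta^{-1}R(\mathbf a,\mathbf b)$ of §2.*
3. *$\mathcal Z^{(r)}$ is a polynomial algebra over the ring $k[g_1,\dots,g_r]$ of Drinfeld modular forms of type $0$ for $\mathrm{GL}_r(A)$.*

This answers the question of [CCHT1]. In particular, no relation of weight less than $q^r$ lifts to rank $r$. In weight $q^r$ exactly one lifts, up to scalars. For $r=2$ it is
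$$E_2(q^2)=(\theta-\theta^q)E_2(1,q^2-1)+(\theta^{q^2}-\theta^q)E_2(1,q-1,q^2-q).\tag{1}$$

### Finite multiple zeta values

Let $\mathcal A=\prod_vA/v\,\big/\bigoplus_vA/v$, where $v$ runs over the monic primes. The $v$-component of $\zeta_{\mathcal A}(\mathbf s)\in\mathcal A$ is the sum defining $\zeta_A(\mathbf s)$, restricted to polynomials of degree less than $\deg v$ and reduced modulo $v$. Let $\mathcal Z_{\mathcal A}$ be the $K$-span of these elements, and put
$$\mathfrak g=\zeta_{\mathcal A}(q)-(\theta-\theta^q)\zeta_{\mathcal A}(1,q-1).$$
Shi [Sh] conjectured a formula for $\dim\mathcal Z_{\mathcal A,w}$. Tsui [Ts1] proved the upper bound. He also formulated part 2 below as the analogue of the Kaneko–Zagier conjecture, and proved that the map is well defined and surjective.

**Theorem B.**

1. *$\mathcal Z_{\mathcal A}$ is a polynomial $K$-algebra, graded by weight, with Hilbert series $(1-x^{q-1})/(1-x-\dots-x^q)$.*
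2. *The rule $\zeta_A(\mathbf s)\mapsto\zeta_{\mathcal A}(\mathbf s)$ defines an isomorphism $\mathcal Z_\infty/(\zeta_A(q-1))\cong\mathcal Z_{\mathcal A}/(\mathfrak g)$.*
3. *For each nonzero element of $\mathcal Z_{\mathcal A}$ there is $c>0$ such that, for all large $d$, its component is nonzero at $cq^d/d$ or more primes of degree $d$.*

### v-adic multiple zeta values

Chang and Mishiba [CM2] defined $v$-adic values $\zeta_A(\mathbf s)_v$ and showed that $\zeta_A(\mathbf s)\mapsto\zeta_A(\mathbf s)_v$ defines a linear map $\phi_v$ on $\mathcal Z_\infty$. Chang, Chen and Mishiba [CCM1] proved that $\phi_v$ is multiplicative and conjectured that $\zeta_A(q-1)$ generates its kernel. Tsui [Ts2] studied the weight grading. Matsuzuki [Ma], building on [Che], proved an analogous statement on transcendence degrees when $\deg v=1$, for polylogarithms at points of the open unit disc.

**Theorem C.** *For every finite place $v$, the kernel of $\phi_v$ is $\zeta_A(q-1)\mathcal Z_\infty$. The same holds with coefficients in $\overline K$. The $v$-adic multiple zeta values span a graded polynomial algebra with Hilbert series $(1-x^{q-1})(1-x^q)/(1-x-\dots-x^q)$.*

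### Method

We show that the truncated sums, as functions of the truncation point, form a polynomial ring (Theorem 5). Each of the three theorems then becomes a statement of algebraic independence.

The relations of §2 generalize the rank one relations of Thakur, Todd and Ngo Dac (see [ND], [CCM2]). For linear relations among rank one truncated sums, see [Hu]. Section 3 adapts ideas from Karr's theory of summation in difference fields [Ka]. The dimension counts in §§4 and 7 are a form of Mahler's method (compare [De], [AF]). The rank one theorem is used only for the comparisons with $\mathcal Z_\infty$ in Theorems B and C.

## 2. Truncated sums and their relations

Fix $r\ge1$ and $Q=q^r$. We drop the normalization $z_r=1$ and work in $\mathcal O=\mathcal O(\Omega^r)[z_r^{\pm1}]$. The functions of weight $w$ are the $z_r^{-w}F(z/z_r)$. Since $\Omega^r$ is smooth and connected, $\mathcal O$ is a domain. Let $L$ be its fraction field. The sums below converge locally uniformly, in any order, by the estimate in [CCHT1, Prop. 2.1].

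Order $I=\{1,\dots,r\}\times\mathbb Z_{\ge0}$ lexicographically, and let $\infty$ be larger than all its elements. For $\alpha=(j,d)$ put $\alpha+1=(j,d+1)$ and $\lambda_\alpha=\theta^dz_{r+1-j}$. For $\alpha\le\infty$, let $V_\alpha$ be the $\mathbb F_q$-span of the $\lambda_\beta$ with $\beta<\alpha$. The positive lattice elements are those of the cosets $\lambda_\alpha+V_\alpha$, and $\succ$ compares the subscripts $\alpha$. Put
$$\exp_\alpha(X)=X\prod_{0\ne\lambda\in V_\alpha}(1-X/\lambda),\qquad u_\alpha=\frac1{\exp_\alpha(\lambda_\alpha)}=\sum_{\lambda\in\lambda_\alpha+V_\alpha}\frac1\lambda .$$
The function $u_\alpha$ vanishes nowhere. With $\tau$ the $q$-th power map,
$$\exp_{\alpha+1}=(1-u_\alpha^{q-1}\tau)\exp_\alpha.\tag{2}$$

Let $\mathcal H$ be the $\mathbb F_p$-vector space with basis the indices $[\mathbf s]$, with the ordinary harmonic (stuffle) product. Put $\mathcal H_R=R\otimes\mathcal H$. Brackets denote concatenation, extended linearly. For each $\alpha\le\infty$, the rule
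$$[\mathbf s](\alpha)=\sum_{\alpha>\alpha_1>\dots>\alpha_m}u_{\alpha_1}^{s_1}\cdots u_{\alpha_m}^{s_m}$$
defines a graded algebra homomorphism $\mathcal H_k\to\mathcal O$. By (2) and passage to limits,
$$\exp_\alpha=\sum_{i\ge0}e_i(\alpha)\tau^i,\qquad e_i=(-1)^i[\,q-1,\ q(q-1),\ \dots,\ q^{i-1}(q-1)\,].$$

Let $c_{s,j}\in\mathcal H$ be the coefficient of $X^{s-1}$ in $(\sum_ie_iX^{q^i})^{j-1}$. Define a weight-preserving linear map $\Theta$ by
$$\Theta(1)=1,\qquad\Theta[s,\mathbf b]=\sum_{j=1}^s\big[\,j,\ c_{s,j}\cdot\Theta[\mathbf b]\,\big].$$

**Lemma 1.** *$\Theta[\mathbf s](\alpha)$ is the sum defining $E_r(\mathbf s)$, restricted to $V_\alpha$. The difference $\Theta[\mathbf s]-[\mathbf s]$ is a combination of lexicographically smaller indices. In particular $\Theta$ is bijective.*

*Proof.* We have
$$\sum_{\lambda\in\lambda_\alpha+V_\alpha}\frac1{\lambda-X}=\frac{u_\alpha}{1-u_\alpha\exp_\alpha(X)}.$$
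Expanding in $X$ gives Goss's formula $\sum_\lambda\lambda^{-s}=\sum_jc_{s,j}(\alpha)u_\alpha^j$. Also $c_{s,s}=1$. Both assertions follow by induction on the length of $\mathbf s$. ∎

Define $\gamma_n\in\theta\mathcal H_A$, of weight $q^n-1$, by
$$\gamma_0=\theta,\qquad\gamma_n=\theta^{q^n}e_n-\sum_{i<n}\gamma_ie_{n-i}^{q^i}.$$
Then $\sum_n\gamma_n(\alpha)\tau^n=\exp_\alpha\circ\,\theta\circ\exp_\alpha^{-1}$. So the $g_i=\gamma_i(\infty)$ are the coefficients of the Drinfeld module of the lattice $V_\infty$, and $\Delta=g_r$ vanishes nowhere.

**Lemma 2.** *We have $u_{\alpha+1}\gamma_r(\alpha+1)=u_\alpha^Q$ for all $\alpha\in I$. If $\alpha=(j,0)$, then $\gamma_r(\alpha)=0$.*

*Proof.* The space $V_{(j,0)}$ is an $A$-lattice of rank $j-1<r$, which gives the second assertion.

We have $\theta V_\alpha\subset V_{\alpha+1}$, and the quotient is spanned by some of $z_1,\dots,z_r$. Thus $V_\alpha$ has codimension at most $r$ in $\theta^{-1}V_{\alpha+1}$. It follows that $\phi=\exp_{\alpha+1}\circ\,\theta\circ\exp_\alpha^{-1}$ is a polynomial in $\tau$ of degree at most $r$.

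Write $u=u_\alpha$ and $\gamma_i^+=\gamma_i(\alpha+1)$. By (2), the coefficient of $\tau^i$ in $\phi$, for $i\ge1$, is
$$\gamma_i^+-\gamma_{i-1}^+u^{q^i-q^{i-1}}=\gamma_i(\alpha)-u^{q-1}\gamma_{i-1}(\alpha)^q.\tag{3}$$
Since $\theta\lambda_\alpha=\lambda_{\alpha+1}$, we have $1/u_{\alpha+1}=\phi(1/u)$. Using the left side of (3), this telescopes to $\gamma_r^+u^{-Q}$. ∎

Summing Lemma 2 shows that
$$\mu:=[Q]-[1,\gamma_r]\quad\text{satisfies}\quad\mu(\alpha)=u_\alpha\gamma_r(\alpha)\ \ (\alpha\in I),\qquad\mu(\infty)=0.\tag{4}$$
For $r=2$, the equation $\mu(\infty)=0$ is (1). Indeed,
$$\gamma_2=(\theta^{q^2}-\theta^q)e_2+(\theta-\theta^q)(e_1^{q+1}-e_2).$$
Here $e_2(\alpha)$ is the truncation of $E_r(q-1,q^2-q)$, and expanding $X/\exp_\alpha(X)$ shows that $(e_1^{q+1}-e_2)(\alpha)$ is the truncation of $E_r(q^2-1)$.

For indices $\mathbf a,\mathbf b$ put
$$R(\mathbf a,\mathbf b)=[\mathbf a,Q,\mathbf b]+[\mathbf a,Q\boxplus\mathbf b]-\big[\mathbf a,1,\gamma_r\cdot[\mathbf b]\big]-\big[\mathbf a\boxplus1,\gamma_r\cdot[\mathbf b]\big].$$
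Here $Q\boxplus\mathbf b$ adds $Q$ to the first entry of $\mathbf b$, and $\mathbf a\boxplus1$ adds $1$ to the last entry of $\mathbf a$. Such a term is omitted if the index concerned is empty.

**Proposition 3.** *We have $R(\mathbf a,\mathbf b)(\infty)=0$. The $R(\mathbf a,\mathbf b)$, together with the $\Theta[\mathbf s]$ for $\mathbf s\in\mathcal I_Q$, span $\mathcal H_K$.*

*Proof.* Let $[\mathbf a]_{\ge\beta}$ be the sum $[\mathbf a](\infty)$ restricted to subscripts $\ge\beta$. By Lemma 2,
$$\sum_{\alpha\in I}[\mathbf a]_{\ge\alpha+1}\,u_\alpha^Q\,[\mathbf b](\alpha+1)=\sum_{\beta\in I}[\mathbf a]_{\ge\beta}\,u_\beta\,\gamma_r(\beta)\,[\mathbf b](\beta).$$
Separating the terms in which two subscripts coincide gives $R(\mathbf a,\mathbf b)(\infty)=0$.

An index $\mathbf s\notin\mathcal I_Q$ has the form $(\mathbf a,Q\boxplus\mathbf b)$ with $\mathbf b\neq\emptyset$, or the form $(\mathbf a,Q)$, in which case we take $\mathbf b=\emptyset$. Since $\theta\mid\gamma_r$, the element $R(\mathbf a,\mathbf b)$ is congruent modulo $\theta$ to $[\mathbf s]$ plus lexicographically smaller indices. Choose one such element for each $\mathbf s\notin\mathcal I_Q$, and take $\Theta[\mathbf s]$ for $\mathbf s\in\mathcal I_Q$. In each weight, the resulting matrix is unitriangular modulo $\theta$, hence invertible over $K$. ∎

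## 3. The ring of truncated sums

Regard $f\in\mathcal H_k$ as the function $\alpha\mapsto f(\alpha)$ from $I$ to $\mathcal O$. Let $\mathcal T$ be the graded algebra of these functions. Let $u$ be the function $\alpha\mapsto u_\alpha$, and put $\mathcal S=\mathcal T[u]$. Define $(\sigma f)(\alpha)=f(\alpha+1)$ and $\delta=\sigma-1$. Then
$$\delta:\mathcal T\to u\mathcal S\ \text{ is surjective, with kernel }k.\tag{5}$$
The image is as stated because $\delta[s,\mathbf b]=u^s[\mathbf b]$. For the kernel, note that each $f\in\mathcal T$ satisfies $f(1,0)\in k$ and $f(j+1,0)=\lim_df(j,d)$.

List the indices in order of nondecreasing weight. Keep an index if its image is not in the subalgebra of $\mathcal S$ generated by $u,\gamma_1,\dots,\gamma_r$ and the indices already kept. Call the resulting elements $y_1,y_2,\dots$, and put
$$\mathcal S_n=k[u,\gamma_1,\dots,\gamma_r,y_1,\dots,y_n].$$
Then $\mathcal S=\bigcup\mathcal S_n$. By (3) and the construction,
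$$\delta\gamma_i\in u\,k[u,\gamma_1,\dots,\gamma_{i-1}],\qquad\delta y_n\in u\,\mathcal S_{n-1}.\tag{6}$$

From now on we abbreviate $(r,d)\in I$ to $d$. For $f\in\mathcal S$ put $f(\infty)=\lim_df(d)$, so that $u(\infty)=0$. Let $Z_n=\{f(\infty):f\in\mathcal S_n\}$.

**Lemma 4.** *For $f\in\mathcal S_n$ there are unique $c_j(f)\in\Delta^{-j}Z_n$ such that, at each point $z$ and for each $M$,*
$$f(d)=\sum_{j<M}c_j(f)u_d^j+O(|u_d|^M)\qquad(d\to\infty).\tag{7}$$
*If $f$ has weight $w$, then $c_j(f)$ has weight $w-j$.*

*Proof.* Uniqueness holds because $0\ne u_d\to0$. It implies the assertion about weights.

Put $x_d=u_d/\Delta$. Call a sequence *$M$-expandable* if it equals $c+\Delta x_dF(x_d)+O(|u_d|^M)$ with $c\in Z_n$ and $F\in Z_n[X]$. These sequences form a ring containing $(u_d)$. We show by induction on $M$ that it contains $\mathcal S_n$.

Let $f\ne u$ be one of the generators of $\mathcal S_n$, and write $\delta f=ug$ with $g\in\mathcal S_n$. By Lemma 2, $|u_{d+1}|=|u_d|^Q/|\Delta|$ for large $d$. Hence
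$$f(\infty)-f(d)=\sum_{i\ge d}u_ig(i)=O(|u_d|),$$
which is the case $M=1$.

Assume the assertion for $M$. Applied to $\sigma\gamma_r\in\mathcal S_n$, it gives $\gamma_r(d+1)=\Delta(1+x_dF(x_d))+O(|u_d|^M)$. By Lemma 2,
$$x_{d+1}=\Delta^{Q-2}x_d^QF_1(x_d)+O(|u_d|^{M+Q})\quad\text{for some }F_1\in Z_n[X].$$
Substitute this into the expansion of $f$ at $d+1$, whose error is $O(|u_d|^{QM})$. This shows that $f(d+1)$ is $(M+1)$-expandable. So is $u_dg(d)$, and therefore so is $f(d)=f(d+1)-u_dg(d)$. ∎

**Remark.** The coefficients were constructed algebraically. The estimates used only that $\Delta\ne0$ and that $f(d)\to f(\infty)$ for all $f\in\mathcal S$. So (7) holds, with the same coefficients, for any non-archimedean absolute value in which these limits hold.

We obtain an algebra homomorphism
$$\iota:\mathcal S\to L[[U]],\qquad\iota f=\sum_jc_j(f)U^j,$$
with $\iota u=U$. Let $\sigma$ act on $L((U))$ by fixing $L$ and substituting $U^Q/\iota(\sigma\gamma_r)$ for $U$. By uniqueness, $\iota(\sigma f)=\sigma(\iota f)$ for $f\in\mathcal T$.

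We also need the fact that
$$\det(\partial g_i/\partial z_j)\ne0.\tag{8}$$
To see this, suppose a tangent vector kills $g_1,\dots,g_r$. It then kills every $e_i(\infty)$, since these lie in $K[g_1,\dots,g_r]$. Applying it to $\sum_ie_i(\infty)z_j^{q^i}=0$ shows that it kills every $z_j$, so it is zero. In particular the $g_i$ are algebraically independent over $k$.

**Theorem 5.** *For every $r\ge1$, the map $\iota$ is injective, and*
$$\mathcal S=k[u,\gamma_1,\dots,\gamma_r,y_1,y_2,\dots],\qquad\mathcal T=k[\mu,\gamma_1,\dots,\gamma_r,y_1,y_2,\dots]$$
*are polynomial rings in the displayed generators. The fixed field of $\sigma$ in $\operatorname{Frac}\mathcal S$ is $k$. The Hilbert series of $\mathcal T$ is $1/(1-x-\dots-x^Q)$.*

*Proof.* We prove by induction on $n$ that the images under $\iota$ of the generators of $\mathcal S_n$ are algebraically independent. For $n=0$, divide a putative relation by a power of $u$ and set $U=0$. This would give a relation among the $g_i$.

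Assume the assertion for $n$. Identify the polynomial ring $P=\mathcal S_n$ with its image, and put $F=\operatorname{Frac}P\subset L((U))$. Define two $k$-algebra endomorphisms of $F$:

- $\rho$ fixes $u$ and sends $\gamma_i,y_j$ to $\sigma\gamma_i,\sigma y_j$. By (6), it is an automorphism of $P$.
- $\varphi$ fixes the $\gamma_i$ and $y_j$, and sends $u$ to $u^Q/\gamma_r$.

Then $\sigma=\rho\varphi$ on $F$. We record three facts.

**(a)** *If $f\in P$ and $\sigma f\in P$, then $f\in k[\mu,\gamma_1,\dots,\gamma_r,y_1,\dots,y_n]\subset\mathcal T$.*

Write $f=\sum f_ju^j$ with $f_j$ free of $u$. Then $\varphi f=\sum f_j\gamma_r^{-j}u^{Qj}$ lies in $P$, so $\gamma_r^j\mid f_j$. Now use $\mu=u\gamma_r$.

**(b)** *If $0\ne f\in P$ and $\sigma f=cf$ with $c\in k$, then $f\in k$.*

Since $\sigma$ multiplies $\operatorname{ord}_U$ by $Q$, we have $\operatorname{ord}_Uf=0$. Comparing constant terms gives $c=1$. Now apply (a) and (5).

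**(c)** *If $f\in F$ and $\sigma f-f\in P$, then $f\in P$.*

Write $f=N/D$ in lowest terms. The ring $P[1/\gamma_r]$ is free over its image under $\varphi$. By flatness, $\varphi N$ and $\varphi D$ are coprime in it. Hence $\sigma N/\sigma D$ is in lowest terms in $P[1/\sigma\gamma_r]$.

This fraction differs from $N/D$ by a polynomial, and $\sigma\gamma_r=\rho\gamma_r$ is prime. Therefore $\sigma D=c(\sigma\gamma_r)^mD$ with $c\in k^\times$ and $m\in\mathbb Z$. The map $\sigma$ is injective and preserves weights, so comparing top weights gives $m=0$. By (b), $D\in k$. This proves (c).

By (b) and (c), $F^\sigma=k$.

Now put $y=\iota y_{n+1}$, so that $\sigma y=y+a$ with $a\in P$. Suppose that $y$ is algebraic over $F$. Let $m\ge0$ be minimal such that $b=y^{p^m}$ is separable over $F$.

*Step 1: $b\in P$.* Let $h(Y)$ be the minimal polynomial of $b$. The polynomial $h^\sigma(Y+a^{p^m})$ is monic of the same degree and vanishes at $b$, so it equals $h(Y)$. Thus the nonzero element $h'(b)$ is fixed by $\sigma$. Its minimal polynomial over $F$ then has coefficients in $F^\sigma=k$, so $h'(b)\in k^\times$.

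The group $k^\times$ acts on $L((U))$ by $z\mapsto c^{-1}z$ and $U\mapsto cU$. This action preserves $F$ and multiplies elements of weight $w$ by $c^w$. By uniqueness of $h$, the element $h'(b)$ has weight $(\deg h-1)\operatorname{wt}(b)$. So $\deg h=1$. By (c), $b\in P$.

*Step 2: $m=0$.* Suppose $m>0$. If some $\partial b/\partial y_j$ is nonzero, take the largest such $j$. Differentiate $\sigma b-b=a^{p^m}$ with respect to $y_j$. By (6), this gives $\sigma(\partial b/\partial y_j)=\partial b/\partial y_j$. But this element has weight $p^m\operatorname{wt}(y_{n+1})-\operatorname{wt}(y_j)>0$, contrary to (b). So all $\partial b/\partial y_j$ vanish.

The derivations $\partial/\partial z_1,\dots,\partial/\partial z_r,\partial/\partial U$ of $L((U))$ kill $b=y^{p^m}$. The Jacobian of $(\iota\gamma_1,\dots,\iota\gamma_r,U)$ with respect to them is nonzero, because its constant term is (8). By the chain rule, $\partial b/\partial\gamma_i=\partial b/\partial u=0$. Thus $b$ is a $p$-th power in $P$, contradicting the minimality of $m$.

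*Step 3.* We now have $y=b\in P$ and $\sigma b=b+a\in P$. By (a), $b\in\mathcal T$, and $\delta(y_{n+1}-b)=a-a=0$. By (5), $y_{n+1}\in b+k\subset\mathcal S_n$. This contradicts the choice of $y_{n+1}$ and completes the induction.

The description of $\mathcal T$ follows from (a). It shows that the Hilbert series satisfy $(1-x)H_{\mathcal S}=(1-x^Q)H_{\mathcal T}$. By (5), $H_{\mathcal T}-1=xH_{\mathcal S}$. These two equations give the stated formula. ∎

**Corollary 6.** *The $L$-linear extension $L\otimes_k\mathcal S\to L[[U]]$ of $\iota$ is injective. If $0\ne f\in L\otimes_k\mathcal S$, then $f(d)\ne0$ for all large $d$.*

*Proof.* Take a shortest relation $\sum c_if_i=0$ with $c_i\in L^\times$ and with $f_i\in\operatorname{Frac}\mathcal S$ linearly independent over $k$. After division, $f_1=1$. Applying $\delta$ gives a shorter relation, so the $\delta f_i$ with $i\ge2$ are dependent over $k$. A nontrivial $k$-combination of these $f_i$ is then fixed by $\sigma$, so it lies in $k=kf_1$. This is a contradiction. The second assertion follows from (7) at a suitable point $z$. ∎

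## 4. Proof of Theorem A

Let $r\ge2$. Let $L'\subset L$ be the field defined like $L$ in rank $r-1$, in the variables $z'=(z_2,\dots,z_r)$.

**Proposition 7.** *The functions $g_1,\dots,g_r,y_1(\infty),y_2(\infty),\dots$ are algebraically independent over $L'$.*

*Proof.* Let $\Lambda'=Az_2+\dots+Az_r$, with Drinfeld module $\phi'$, and put $t=1/\exp_{\Lambda'}(z_1)$. For monic $a\in A$, put $N_a=q^{(r-1)\deg a}$ and
$$t_a=\frac1{\exp_{\Lambda'}(az_1)}=\frac1{\phi'_a(1/t)}=\frac{t^{N_a}}{\psi_a(t)}.$$
Here $\psi_a\in L'[t]$ has degree less than $N_a$, and $\psi_a(0)\ne0$. We have $u_d=\sum_{\deg a=d}t_a$. By [CCHT1, Prop. 2.3] and its proof, for $d\le\infty$,
$$\Theta[\mathbf s](d)=\sum_{i=0}^mE_{r-1}(s_{i+1},\dots,s_m;z')\sum_{d>\deg a_1>\dots>\deg a_i}G_{s_1}(t_{a_1})\cdots G_{s_i}(t_{a_i}).\tag{9}$$
The Goss polynomial $G_s\in L'[X]$ has degree $s$ and no constant term.

These functions are determined by their $t$-expansions [BBP, Prop. 5.4], and (9) may be expanded term by term [CCHT2, §2]. We therefore regard all $f(d)$ and $f(\infty)$, for $f\in\mathcal S$, as elements of $L'((t))$. Since $N_a\to\infty$, we have $f(d)\to f(\infty)$ $t$-adically. By the Remark, (7) holds $t$-adically.

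For large $d$, Lemma 2 gives $\operatorname{ord}_tu_{d+1}=Q\operatorname{ord}_tu_d-\operatorname{ord}_t\Delta$. These orders tend to infinity. So there is $c>0$ with $\operatorname{ord}_tu_d\ge cQ^d$ for large $d$.

Let $0\ne f\in L'\otimes\mathcal S$ involve only weights $\le w$. By (9) and Lemma 1, $f(d)$ is a polynomial of degree at most $w$ in the $t_a$ with $\deg a\le d$. Hence $f(d)\prod_{\deg a\le d}\psi_a^w$ is a polynomial in $t$ of degree at most
$$w\sum_{\deg a\le d}N_a=w\sum_{i\le d}Q^i\le2wQ^d.$$
It is nonzero for large $d$ by Corollary 6, so $\operatorname{ord}_tf(d)\le2wQ^d$. Comparing with (7), we obtain
$$\operatorname{ord}_U\iota f\le2w/c.\tag{10}$$

Suppose that the $N=r+n$ generators of $Z_n$ are algebraically dependent over $L'$. Then the $L'$-span of the elements of $Z_n$ of weight $\le W$ has dimension $O(W^{N-1})$.

By Theorem 5, the part of $L'\otimes\mathcal S_n$ of weight $\le w$ has dimension $\gg w^{N+1}$. For $f$ in this space, Lemma 4 puts $\Delta^jc_j(f)$ in the span just described, with $W=w+j(Q-2)$. So the vanishing of all $c_j(f)$ with $j\le2w/c$ imposes only $O(w^N)$ linear conditions. For large $w$ there is a nonzero solution, contradicting (10). ∎

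Since $z_r\in L'$, the independence persists after multiplying each generator by $z_r^{\mathrm{weight}}$, that is, after restricting to $z_r=1$. By Lemma 1 and Theorem 5,
$$\mathcal Z^{(r)}\cong\mathcal T/(\mu)=k[\gamma_1,\dots,\gamma_r,y_1,y_2,\dots].$$
This proves part 3 and the dimension formula. The same series counts the indices in $\mathcal I_Q$ by weight. By Proposition 3, the corresponding $E_r(\mathbf s)$ span, so they form a basis. Proposition 3 now shows that the kernel of $f\mapsto f(\infty)$ on $\mathcal H_k$ is spanned by the $R(\mathbf a,\mathbf b)$. Since $E_r(\mathbf s)=\Theta[\mathbf s](\infty)$, part 2 follows. ∎

## 5. Rank one

From now on $r=1$. Let $\mathcal T_K$ be the image of $\mathcal H_K$. An element of $\mathcal T_K[u]$ of weight $w$ is $z_1^{-w}$ times a $K$-valued sequence. For such elements, linear independence over $K$ implies linear independence over $k$. So Theorem 5 and (6) descend to $K$:
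$$\mathcal T_K=K[\gamma,\mu,y_1,y_2,\dots],\qquad\gamma=(\theta-\theta^q)[q-1],\qquad\mu=[q]-(\theta-\theta^q)[1,q-1].$$

Set $z_1=1$. A nonzero $f=\sum_wf_w\in\mathcal T_K$ still satisfies $f(d)\ne0$ for all large $d$, by Corollary 6 applied to $\sum_wz_1^w\otimes f_w$.

Passage to the limit gives a surjection $\mathcal T_K/(\mu)\to\mathcal Z_\infty$. By Theorem 5 and the rank one theorem, both sides are graded with the same Hilbert series. Hence
$$\mathcal Z_\infty\cong\mathcal T_K/(\mu).\tag{11}$$

By Carlitz's formula, $u_d=1/\ell_d$, where $\ell_d=\prod_{i=1}^d(\theta-\theta^{q^i})$. For $d\ge1$ define
$$\eta(d)=\theta^{q^d},\qquad X(d)=1/\ell_{d-1},$$
and give these sequences weights $0$ and $1$. Lemma 2 and (4) give
$$u=X/(\theta-\eta),\qquad\mu=X^q,\qquad\gamma=(\theta-\eta)X^{q-1}.\tag{12}$$
Thus $\mathcal T_K$ embeds in the polynomial ring $\mathcal D=K[\eta,X,y_1,y_2,\dots]$. This ring has three properties.

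**(D1)** *If $0\ne f\in\mathcal D$, then $f(d)\ne0$ for all large $d$.* Indeed, $f^q$ is a nonzero polynomial in $(\theta-\eta)^q=\gamma^q/\mu^{q-1}$, $\mu$ and the $y_i$. Multiplying it by a power of $\mu$ gives a nonzero element of $\mathcal T_K$.

**(D2)** *The shift preserves weights, and*
$$\sigma\eta=\eta^q,\qquad\sigma X=\frac X{\theta-\eta},\qquad\sigma y_i-y_i\in X\,K[\eta,(\theta-\eta)^{-1},X,y_1,\dots,y_{i-1}].$$
This follows from (6) and (12).

**(D3)** *If $\omega$ is a monomial of weight $\le w$ in $X$ and the $y_i$, then $\ell_{d-1}^w\omega(d)$ lies in $A$ and has degree at most $wq^d$.* Indeed, $\omega(d)$ is a sum of products of at most $w$ factors $1/\ell_i$ with $i<d$, and $\deg\ell_{d-1}<q^d$.

## 6. Proof of Theorem B

The homomorphism $\mathcal T_K\to\mathcal A$ given by $f\mapsto(f(\deg v)\bmod v)_v$ sends $\Theta[\mathbf s]$ to $\zeta_{\mathcal A}(\mathbf s)$. Its image is therefore $\mathcal Z_{\mathcal A}$. It sends $\mu$ to $\mathfrak g$, and it kills $\gamma$ by (12).

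**Proposition 8.** *Let $f\in\mathcal T_K\setminus\gamma\mathcal T_K$. There is an integer $\nu$ such that, for all large $d$, more than $q^{d-\nu}/d$ primes $v$ of degree $d$ satisfy $f(d)\not\equiv0\pmod v$.*

This gives part 3 of Theorem B and the isomorphism $\mathcal Z_{\mathcal A}\cong\mathcal T_K/(\gamma)$, hence part 1. By (11), both sides of part 2 are then $\mathcal T_K/(\gamma,\mu)$, and $\zeta_A(\mathbf s)$ and $\zeta_{\mathcal A}(\mathbf s)$ both correspond to $\Theta[\mathbf s]$.

*Proof of Proposition 8.* Suppose $f$ involves only weights $\le w$. Let $\omega$ be the column of all monomials of weight $\le w$ in $X$ and the $y_i$, and let $n$ be its length.

Write $f=b(\eta)\omega$ with a row $b\in K[\eta]^n$. Since $\gamma\nmid f$, (12) gives $b(\theta)\ne0$. By (D2), $\sigma\omega=\Phi(\eta)\omega$, where $\Phi$ has entries in $K[\eta,(\theta-\eta)^{-1}]$. For a suitable ordering, $\Phi$ is triangular with powers of $\theta-\eta$ on the diagonal.

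*Step 1: linear algebra.* Put $C=w+3$ and fix $\nu$ with $q^\nu>nC$. The polynomial $\pi=\eta^{q^\nu}-\theta$ is irreducible in $K[\eta]$. Choose $D\in A[\eta]$, prime to $\pi$, such that
$$B=D\cdot b(\eta^{q^\nu})\,\Phi(\eta^{q^{\nu-1}})\cdots\Phi(\eta)\in A[\eta]^n.$$
Then $B\omega=D\,\sigma^\nu f$. Modulo $\pi$, the matrices in this product are invertible and $b(\eta^{q^\nu})\equiv b(\theta)$. So $B\not\equiv0\pmod\pi$.

Let $\mathcal V$ be the space of columns $c\in K[\eta]^n$ of degree at most $C$. Write the remainder of $Bc$ modulo $\pi$ as $\sum_{i<q^\nu}R_i(c)\eta^i$. Let $\mathcal N\subset\mathcal V$ be the common kernel of the $K$-linear forms $R_i$.

The set $\mathcal N$ does not span $K(\eta)^n$. Otherwise $n$ of its elements would have a nonzero determinant of degree at most $nC<q^\nu$. This determinant would be invertible modulo $\pi$, forcing $B\equiv0$.

So some nonzero row $\chi\in A[\eta]^n$ annihilates $\mathcal N$. The map $c\mapsto\chi c$ then factors through the $R_i$. After multiplying $\chi$ by a nonzero element of $A$, we have
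$$\chi c=\sum_ih_i(\eta)R_i(c)\quad\text{for all }c\in\mathcal V,\qquad h_i\in A[\eta].\tag{13}$$

*Step 2: for all large integers $m$, if $W\in A^n$ has degree less than $Cm$ and $\pi(\theta^m)$ divides $B(\theta^m)W$, then $\chi(\theta^m)W=0$.*

Here $O(1)$ denotes a bound independent of $m$ and $W$. Call a polynomial in $\theta$ *sparse* if all its exponents lie within $O(1)$ of multiples of $m$.

First allow $\deg W<(C+1)m$. Write $W=c(\theta^m)$, where $c\in\mathcal V$ has coefficients in $A$ of degree less than $m$. Since $\pi$ is monic in $\eta$, each $R_i(c)$ lies in $A$ and has degree at most $m+O(1)$.

The polynomial $\sum_iR_i(c)\theta^{im}$ is divisible by $\pi(\theta^m)=\theta^{mq^\nu}-\theta$ and has degree at most $mq^\nu+O(1)$. The quotient has bounded degree, so this polynomial is sparse. Its summands can overlap only within $O(1)$ of multiples of $m$. Hence each $R_i(c)$ is sparse. By (13), $\chi(\theta^m)W$ is sparse.

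If $\deg W<Cm$, this applies both to $W$ and to $\theta^{\lfloor m/2\rfloor}W$. For large $m$, a nonzero polynomial and its product with $\theta^{\lfloor m/2\rfloor}$ cannot both be sparse. This proves Step 2.

*Step 3.* Let $d=j+\nu$ be large, and put $m=q^j$. Suppose that $f(d)\not\equiv0$ for at most $m/d$ primes of degree $d$. Let $G$ be the product of these primes and of all primes whose degree is a proper divisor of $d$. Then $\deg G\le m+2q^{d/2}\le2m$.

By (D3), $W=G\,\ell_{j-1}^w\,\omega(j)$ lies in $GA^n$ and has degree less than $Cm$. The polynomial
$$B(\theta^m)W=G\,\ell_{j-1}^w\,D(\theta^m)\,f(d)$$
is divisible by $G$ and by all the remaining primes of degree $d$. It is therefore divisible by $\theta^{q^d}-\theta=\pi(\theta^m)$. By Step 2, $(\chi\omega)(j)=0$. But $\chi\omega$ is a fixed nonzero element of $\mathcal D$, so this contradicts (D1). ∎

## 7. Proof of Theorem C

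Let $v$ be a monic prime of degree $h$. Let $\xi\in K_v$ be the root of $v$ congruent to $\theta$, and put $K'=K(\xi)$ and $T=\eta-\xi$. In this section $d$ tends to infinity through multiples of $h$. Then
$$\operatorname{ord}_vT(d)=q^d,\qquad\operatorname{ord}_vX(d)=1-d/h.$$

### Expansions

Say that a sequence $(x_d)$ in $K_v$ has the *expansion* $F=\sum_jF_j(X)T^j\in K_v[X][[T]]$ if, for every $M$,
$$\operatorname{ord}_v\Big(x_d-\sum_{j<M}F_j(X(d))\,T(d)^j\Big)\ge Mq^d-O(d).$$
Expansions are unique, since $|X(d)|_v\to\infty$. They respect sums and products. The shift $\psi=\sigma^h$ acts on them by
$$\psi T=T^{q^h},\qquad\psi X=X\prod_{i<h}\big(\theta-\xi^{q^i}-T^{q^i}\big)^{-1}\in v^{-1}X\big(1+TK'[[T]]\big).$$

**Lemma 9.** *Each $y_i$ has an expansion $Y_i+H_i$ with $Y_i\in K_v$. Here $H_i$ is a $K'[[T]]$-linear combination of monomials in $X,Y_1,\dots,Y_{i-1}$ that are divisible by $X$ and have the weight of $y_i$, where $Y_j$ is given the weight of $y_j$.*

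*Proof.* By (D2) and induction, $\psi y_i-y_i$ has an expansion of the shape required of $H_i$.

For $a\ge1$, the operator $\psi-1$ is bijective on $X^aK'[[T]]$. Indeed, $\psi$ is topologically nilpotent on $X^aTK'[[T]]$ and acts on the quotient as $v^{-a}\ne1$. So the expansion of $\psi y_i-y_i$ equals $(\psi-1)H_i$ for some $H_i$ of the required shape.

For $M\ge1$, let $x_d$ be $y_i(d)$ minus the value at $d$ of the terms of $H_i$ of $T$-degree less than $M$. Then $\operatorname{ord}_v(x_{d+h}-x_d)\ge Mq^d-O(d)$. So $x_d$ converges at this rate to a limit $Y_i$, which does not depend on $M$. ∎

Thus every element of $\mathcal D$ has an expansion.

**Proposition 10.** *The $Y_i$ are algebraically independent over $K$, and hence over $\overline K$.*

*Proof.* Consider the $f\in K[\eta,X,y_1,\dots,y_n]$ of weight at most $w$ and degree at most $w$ in $\eta$. They form a $K$-space of dimension $\gg w^{n+2}$.

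If $f\ne0$, then (D1) and (D3) give $\operatorname{ord}_vf(d)\le2wq^d+O(1)$ for large $d$. So the expansion of $f$ is not divisible by $T^{2w+1}$. Hence $f$ is determined by the coefficients of $X^aT^j$ with $a\le w$ and $j\le2w$.

These $O(w^2)$ coefficients lie in the $K'$-span of the monomials of weight $\le w$ in $Y_1,\dots,Y_n$. If $Y_1,\dots,Y_n$ were algebraically dependent, this span would have $K$-dimension $O(w^{n-1})$. We would get $w^{n+2}=O(w^{n+1})$, which is false. ∎

Let $\kappa:\mathcal D\to K_v$ take the coefficient of $X^0T^0$ in the expansion. It is a $K$-algebra homomorphism with $\kappa(X)=0$ and $\kappa(y_i)=Y_i$. By (12) and Proposition 10,
$$\ker(\kappa|_{\mathcal T_K})=(\gamma,\mu).\tag{14}$$
If $f\in\mathcal D$ and $f(d)$ converges $v$-adically, then its limit is $\kappa(f)$. Indeed, the coefficient of $T^0$ is then a polynomial in $X$ that stays bounded as $|X(d)|_v\to\infty$, so it is constant.

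### Comparison with the values of Chang and Mishiba

We recall the definition of the $v$-adic star polylogarithms at $\mathbf1=(1,\dots,1)$ from [CM1, §§3–4].

For $\mathbf s=(s_1,\dots,s_m)$, put $n_l=s_l+\dots+s_m$. We use matrices with blocks of sizes $n_1,\dots,n_m$. Let $N$ be block diagonal, with upper triangular nilpotent Jordan blocks. Let $J$ have the entry $(-1)^{l'-l}$ in the lower left corner of block $(l,l')$ for $l\le l'$, and zeros elsewhere. The operator $\varrho_\theta=\theta+N+J\tau$ defines a $t$-module $a\mapsto\varrho_a$, with logarithm $\log$.

Let $\mathbf p$ be the column whose $l$-th block is $(0,\dots,0,(-1)^{m-l})$. For a suitable $0\ne a\in A$, the series $\log(\varrho_a\mathbf p)$ converges $v$-adically. By definition, its $n_1$-th coordinate is
$$(-1)^{m-1}\,a\,\operatorname{Li}^\star_{(s_m,\dots,s_1)}(\mathbf1)_v.$$

Write the $n_1$-th row of $\log$ as $\sum_i\mathbf r_i\tau^i$. The functional equation of $\log$ gives $\mathbf r_0N=0$ and
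$$\mathbf r_i(\theta-\theta^{q^i}-N)=\mathbf r_{i-1}J\qquad(i\ge1).\tag{15}$$
By induction on $i$, as in [CM1, §3], the last entry of the $l$-th block of $\mathbf r_i$ is
$$p_{i,l}=(-1)^{l-1}\ell_i^{-n_l}\sum_{0\le i_1\le\dots\le i_{l-1}<i}\ell_{i_1}^{-s_1}\cdots\ell_{i_{l-1}}^{-s_{l-1}}.$$

Put $\Lambda_d=\sum_{i<d}\mathbf r_i\tau^i$. Then $\Lambda_d(\mathbf p)=(-1)^{m-1}f^\star(d)$, where $f^\star\in\mathcal T_K$ is the truncated star sum
$$f^\star(d)=\sum_{0\le i_1\le\dots\le i_m<d}\ell_{i_1}^{-s_1}\cdots\ell_{i_m}^{-s_m}.$$
For a column $\mathbf x$ with entries in $A$, (15) gives
$$\Lambda_d(\varrho_\theta\mathbf x)-\theta\Lambda_d(\mathbf x)=\mathbf r_{d-1}J\,\tau^d\mathbf x.$$

As a sequence in $d$, the right side belongs to $X\mathcal D$. To see this, note that the entries of $\tau^d\mathbf x$ are fixed polynomials in $\eta(d)$, and those of $\mathbf r_{d-1}J$ are signed sums of the $p_{d-1,l}$. Each $p_{d-1,l}$ is $X(d)^{n_l}$ times a sum truncated at $d-1$. Such sums belong to $\mathcal D$, by induction from
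$$[s,\mathbf b](d-1)=[s,\mathbf b](d)-X(d)^s\,[\mathbf b](d-1).$$

It follows that the sequence $\Lambda_d(\varrho_a\mathbf p)$ lies in $(-1)^{m-1}af^\star+X\mathcal D$. It converges $v$-adically, so its limit is its image under $\kappa$. Therefore
$$\operatorname{Li}^\star_{(s_m,\dots,s_1)}(\mathbf1)_v=\kappa(f^\star).$$

If all $s_i\le q$, the relevant Anderson–Thakur polynomials and Carlitz gamma factors equal $1$. The definition in [CM2] then reads
$$\zeta_A(\mathbf s)_v=\sum_{\mathbf s'}(-1)^{m-\operatorname{length}(\mathbf s')}\operatorname{Li}^\star_{\mathbf s'}(\mathbf1)_v,$$
where $\mathbf s'$ runs over the indices obtained from $\mathbf s$ by replacing some commas with plus signs. The same inclusion–exclusion holds for truncated sums. Hence $\zeta_A(\mathbf s)_v=\kappa([\mathbf s])$ for $\mathbf s\in\mathcal I_q$.

For these indices $\Theta[\mathbf s]=[\mathbf s]$, and the values $\zeta_A(\mathbf s)$ span $\mathcal Z_\infty$. So under (11), the linear map $\phi_v$ is the map induced by $\kappa$. By (14), its kernel is generated by $\gamma(\infty)=(\theta-\theta^q)\zeta_A(q-1)$. Its image is the polynomial ring $K[Y_1,Y_2,\dots]\cong\mathcal T_K/(\gamma,\mu)$, whose Hilbert series is given by Theorem 5. The statement over $\overline K$ follows from Proposition 10 and the rank one theorem. This proves Theorem C. ∎
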